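\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks]{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{construction}[thm]{Construction}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bal}{\boldsymbol{\alpha}}
\newcommand{\bsi}{\boldsymbol{\sigma}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\rank}{\mathrm{rank}}

\title{Pseudorandom Generators for Sparse Polynomials and Constant-Depth Circuits Over Large Fields}
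\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct pseudorandom generators with polylogarithmic seed length for sparse polynomials and, more generally, for algebraic circuits of constant depth. For $n$-variate polynomials of degree $d$ computed by circuits of size $s$, the seed length is $\mathrm{polylog}(nsd)+O(\log q)$ over every field $\mathbb{F}_q$ of size $q\ge Cd^4/\varepsilon^2$ and characteristic greater than $d$. For sparse polynomials we also obtain polylogarithmic seed length in every fixed characteristic, and logarithmic seed length in all characteristics when the individual degree is bounded. This answers a question of Dwivedi, Guo and Volk. The seed length of earlier generators over such fields grows at least linearly with $d$.

The results rest on a general reduction, valid in every characteristic, that turns hitting sets for algebraic circuits into pseudorandom generators.
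\end{abstract}

\section{Introduction}

A pseudorandom generator (PRG) replaces many random bits by a few, in a way that a given class of tests cannot notice. In the algebraic setting the tests are polynomials $f\in\FF_q[x_1,\dots,x_n]$. The generator \emph{fools} $f$ if the value of $f$ on its output is distributed almost as the value of $f$ on a uniform point of $\FF_q^n$.

Most work on this problem restricts the \emph{degree} $d$ of $f$. Over small fields, Viola's generator \cite{Vio09} has seed length exponential in $d$. Chattopadhyay, Hatami, Lee, Lovett, Tal and Viola \cite{CHLLTV26} recently made the dependence polynomial. They also fool Boolean-valued sparse polynomials on Boolean inputs, and constant-depth Boolean circuits with parity gates.

Over large fields, Bogdanov \cite{Bog05} showed how to use the Weil bound, and Derksen and Viola \cite{DV22} identified \emph{indecomposability} as the property that a generator should preserve. Dwivedi, Guo and Volk \cite{DGV24} obtained the essentially optimal seed length $O(d\log n+\log q)$ over fields of size exponential in $d$ and large characteristic. Cohen and Goldgraber \cite{CG26} obtained it in every characteristic once $q\ge C(d\log d)^4/\eps^2$.

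These large-field generators cannot take advantage of $f$ being easy to compute. They are useless, for instance, for polynomials of degree $n$ with $n$ monomials. Dwivedi, Guo and Volk \cite[Section~6]{DGV24} noted that no explicit PRG was known for any natural class of algebraic circuits, and asked for one that fools \emph{sparse} polynomials.

Small \emph{hitting sets} for sparse polynomials have long been known \cite{KS01}, but a PRG has to do more. A square takes only square values, so a PRG must tell squares from other polynomials. Known deterministic tests for sparse perfect powers either restrict the degree (see \cite{CS26}) or take subexponential time \cite{BKRRSS25}.

\subsection{Our Results}

Throughout, $C$ is a sufficiently large absolute constant. We call a generator with seed length $\ell$ \emph{explicit} if it can be computed in time $\poly(n,2^\ell)$. This is the notion needed to derandomize by trying all seeds. It is weaker than computability in time $\poly(n,\ell)$, which we do not claim.

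\begin{thm}\label{thm:depth}
For every $\Delta$ there is a constant $c$ with the following property. Let $\FF_q$ have characteristic greater than $d$ and size $q\ge Cd^4/\eps^2$. Then there is an explicit PRG with error $\eps$ and seed length
\[
(\log nsd)^c+O(\log q)
\]
for $n$-variate polynomials of degree at most $d$ computed by circuits of size $s$ and product-depth $\Delta$ over $\FF_q$.
\end{thm}

The condition on the characteristic is automatic for prime fields of this size. For sparse polynomials we can also treat small characteristic.

\begin{thm}\label{thm:sparse}
Let $\FF_q$ have characteristic $p$ and size $q\ge Cd^4/\eps^2$. The $n$-variate polynomials of degree at most $d$ with at most $s$ monomials have explicit PRGs with error $\eps$ and the following seed lengths:
\begin{enumerate}
\item $(\log nsd)^{O(1)}+O(\log q)$, if $p>d$;
\item $O(\lambda\log\lambda+\log q)$ for every $p$, where $\lambda=p\log d\log s+\log n$;
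\item $O(\delta^2\log(ns\delta)+\log q)$ for every $p$, if each variable has degree at most $\delta$.
\end{enumerate}
\end{thm}

So the seed length is polylogarithmic both over prime fields and over the fields $\FF_{2^m}$. One range is not covered with polylogarithmic seed: large individual degree together with $\mathrm{polylog}(nsd)<p\le d$.

Item~3 is optimal for constant $\delta$ and $n\le s\le 2^n$. Indeed, some nonzero multilinear polynomial with $s$ monomials vanishes on any given $s-1$ points, and fooling $x_1$ requires $\Omega(q)$ seeds. The table compares the bounds, omitting constant factors and the additive term $\log q$.

\begin{center}
\begin{tabular}{l|c|c|c|c}
 & \textbf{Class} & \textbf{Seed Length} & \textbf{Field Size} & \textbf{Char.}\\ \hline
\cite{DGV24} & degree $d$ & $d\log n$ & $d2^d/\eps+d^4/\eps^2$ & $>d(d-1)$\\
\cite{CG26} & degree $d$ & $d\log n$ & $(d\log d)^4/\eps^2$ & any\\
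This paper & constant depth & $\mathrm{polylog}(nsd)$ & $d^4/\eps^2$ & $>d$\\
This paper & sparse & $\mathrm{polylog}(nsd)$ & $d^4/\eps^2$ & $>d$ or fixed\\
This paper & sparse, $\delta=O(1)$ & $\log(ns)$ & $d^4/\eps^2$ & any
\end{tabular}
\end{center}

Behind these results is a reduction from PRGs to hitting sets. Let $\KK=\overline{\FF}_q$.

\begin{defn}\label{defn:test}
Let $f\in\KK[\bx]$ have degree at most $d$. A \emph{test} for $f$ is either a polynomial $f-c$ with $c\in\KK$, or a homogeneous part of degree at most $d$ of $\Gamma(f(\ba+\bx))$, where $\ba\in\KK^n$ and $\Gamma\in\KK[z]$ has degree at most $d$.
\end{defn}

\begin{thm}\label{thm:transfer}
Let $q\ge Cd^4/\eps^2$, let $\EE$ be a finite extension of $\FF_q$, and let $H\subseteq\EE^n$ be nonempty. From $H$ one can construct an explicit generator with seed length $O(\log|H|+\log|\EE|)$ that fools, with error $\eps$, every $f\in\FF_q[\bx]$ of degree at most $d$ whose nonzero tests are all hit by $H$.
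\end{thm}

Tests are only slightly harder to compute than $f$, which gives the following.

\begin{cor}\label{cor:general}
Consider general circuits, formulas, or algebraic branching programs, and let $q\ge Cd^4/\eps^2$. A hitting set $H\subseteq\EE^n$ for polynomials of degree at most $d$ and size $(nsd)^{O(1)}$ over $\KK$ yields a PRG with error $\eps$ and seed length $O(\log|H|+\log|\EE|)$ for polynomials of degree at most $d$ and size $s$ over $\FF_q$ in the same model.
\end{cor}

Conversely, the image of a PRG with error less than $1-d/q$ is a hitting set for the class it fools. Thus, for these models over large fields, fooling the entire output distribution is essentially the same task as black-box identity testing. Since tests have degree at most $d$, Theorem~\ref{thm:transfer} also recovers the known seed length $O(d\log n+\log q)$ for low-degree polynomials.

\subsection{Proof Techniques}

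Following \cite{DV22}, write $f=g(h)$ with $g$ univariate and $h$ indecomposable. The values of an indecomposable polynomial are nearly uniform, so it suffices to find a small subspace on which $h$ stays indecomposable. The difficulty is that $h$ may be much more complicated than $f$. We therefore argue about $f$, and show that it acquires no new \emph{left factor}. That is, if $f$ equals $A(\cdot)$ on the subspace for a separable univariate polynomial $A$, then it does so globally.

Fix $A$. Near a general point, $A^{-1}(f)$ is a power series, and $A$ is a left factor exactly when one branch of this series terminates. The homogeneous parts of the branches are the tests of Definition~\ref{defn:test}. A hitting set therefore detects that a branch does not terminate. Hensel lifting is used in a related way in \cite{DGV24,CG26}, where the polynomials to be hit come from subsets of the roots of $f-t$, and in reductions from factoring to identity testing \cite{KSS15,BKRRSS25}. Lifting $A^{-1}$ instead means that we only ever apply a univariate polynomial to $f$.

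To handle all $A$ at once, we pass a curve through the hitting set and take the span of three random points on it. The first point leaves finitely many candidates for $A$, and the other two rule them out. The points lie in an extension field, as in \cite{CG26}, and we descend to $\FF_q$ by taking traces. This keeps the degree equal to $d$, so $q$ need not depend on $n$ or $s$.

It remains to hit the tests. In small characteristic, powers of a sparse polynomial are still fairly sparse. In large characteristic, the tests have constant-depth circuits, but the hitting sets of Limaye, Srinivasan and Tavenas \cite{LST21} have subexponential size, which is too large for us. Section~\ref{sec:depth} constructs quasi-polynomial ones using the hardness-to-randomness scheme of \cite{NW94,KI04}.

The required lower bound is proved there in full. It is a tool, and we claim no priority for it. It combines the unbalanced weights of \cite{LST21,AGKST23}, a rank measure in the style of projected shifted partials \cite{KLSS17}, and the use of Newton's identities to open product gates \cite{SW01}.\footnote{We recall the idea of ordering commuting operators so that they pass through a small graded piece from a recent OpenAI preprint on homogeneous depth-five circuits. This attribution is from memory, and no result of that work is used.} Extracting a root as a residue is in the spirit of \cite{BKRRSS25}.

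\section{Preliminaries}

\paragraph{Notations.}
We write $p$ for the characteristic of $\FF_q$, $\bU_S$ for the uniform distribution on $S$, and $\be_i$ for the $i$-th unit vector. We assume $n,s,d\ge2$ and $0<\eps<1$. Circuits have unbounded fan-in, and their sum gates compute linear combinations. The \emph{size} is the number of gates and wires. The \emph{product-depth} is the largest number of product gates on a path.

\paragraph{Pseudorandom Generators and Hitting Sets.}
A map $G:S\to\FF_q^n$ \emph{fools} $f$ with error $\eps$ if $f(G(\bU_S))$ and $f(\bU_{\FF_q^n})$ are within statistical distance $\eps$. Its seed length is $\log|S|$. A set $H\subseteq\KK^n$ \emph{hits} a polynomial that is nonzero at some point of $H$. A \emph{hitting set} for a class hits all of its nonzero members.

\begin{thm}\label{thm:known}
The following classes of $n$-variate polynomials over $\KK$ have hitting sets of size at most $M$, constructible in time $\poly(M,\log q)$, with points in an extension of $\FF_q$ of size at most $q\cdot\poly(M)$.
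\begin{enumerate}
\item \cite{KS01} Polynomials of degree at most $D$ with at most $S$ monomials, with $M=\poly(n,S,D)$.
\item \cite{GKS17} Sums of $w$ products $\prod_iP_i(x_i)$ with $\deg P_i\le D$, with $M=(nDw)^{O(\log\log w)}$.
\end{enumerate}
\end{thm}

Item~2 is proved in \cite{GKS17} for the larger class of polynomials that have width-$w$ read-once oblivious branching programs in every variable order.

\paragraph{Indecomposable Polynomials.}
A polynomial $A\in\KK[z]$ is a \emph{left factor} of $f$ if $f=A(h)$ for some polynomial $h$ over $\KK$. It is \emph{separable} if $A'\ne0$. Every non-constant $g\in\KK[z]$ can be written uniquely as $g_0(z^{p^e})$ with $g_0$ separable. We call $g_0$ the \emph{separable part} of $g$.

A non-constant polynomial is \emph{indecomposable} over a field if it is not of the form $A(h)$ over that field with $\deg A\ge2$. Every non-constant $f\in\FF_q[\bx]$ equals $g(h)$ for some $g,h$ over $\FF_q$ with $h$ indecomposable over $\FF_q$.

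\begin{lem}\label{lem:facts}
There is an absolute constant $C_0$ such that the following hold.
\begin{enumerate}
\item \cite[Theorem~4.2]{BDN09} If $h\in\FF_q[\bx]$ is indecomposable over $\FF_q$, then it is indecomposable over $\KK$.
\item \cite[Lemma~7]{CN10} A non-constant $h\in\KK[\bx]$ is indecomposable iff $h-t$ is irreducible over $\overline{\KK(t)}$.
\item \cite[Lemma~12]{DV22} If $h\in\FF_q[\bx]$ is indecomposable of degree at most $d$, then $h(\bU_{\FF_q^n})$ is $C_0d^2/\sqrt q$-close to $\bU_{\FF_q}$.
\end{enumerate}
\end{lem}

\begin{lem}\label{lem:maximal}
Let $h\in\KK[\bx]$ be indecomposable, and let $g\in\KK[z]$ have separable part $g_0$. Then every separable left factor $A$ of $g(h)$ satisfies $\deg A\le\deg g_0$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:facts}(2), $\KK(\bx)$ is the function field of a geometrically integral variety over $\KK(h)$. So $\KK(h)$ is algebraically closed in $\KK(\bx)$. If $g(h)=A(h_1)$, it follows that $\KK(g(h))\subseteq\KK(h_1)\subseteq\KK(h)$. The first extension is separable of degree $\deg A$, and the whole extension has separable degree $\deg g_0$.
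\end{proof}

\paragraph{Noether Forms.}
We use the following effective form of the fact that irreducibility is an open condition.

\begin{thm}[{\cite[Theorem~7]{Kal95}}]\label{thm:kaltofen}
For $m\ge2$ there are integer polynomials of degree at most $12m^6$ in the coefficients of a trivariate polynomial $u$ of degree at most $m$, with the following property. Over any field, they all vanish at $u$ iff $\deg u<m$ or $u$ is reducible over the algebraic closure.
\end{thm}

For $m=1$, the coefficients of the linear monomials have the same property.

\paragraph{Hensel Lifting.}
Let $B$ be a commutative $\KK$-algebra, $F$ a power series over $B$, and $A\in\KK[z]$. Suppose that $\zeta\in B$ satisfies $A(\zeta)=F(\mathbf 0)$ and that $A'(\zeta)$ is a unit. Then there is a unique power series $\eta$ over $B$ with $A(\eta)=F$ and $\eta(\mathbf 0)=\zeta$.

\section{Left Factors Along Lines}\label{sec:lines}

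In this section $f\in\KK[\bx]$ is non-constant of degree at most $d$. A \emph{curve} is a tuple $\Lambda\in\KK[\alpha]^n$, and its points are the values $\Lambda(\alpha)$ with $\alpha\in\KK$. If a curve passes through all points of $H$, then a polynomial hit by $H$ vanishes at $\Lambda(\alpha)$ for only finitely many $\alpha$. Hence any finitely many such polynomials are simultaneously nonzero at some point of the curve.

\begin{defn}\label{defn:good}
A curve $\Lambda$ is \emph{good} for $f$ if:
\begin{enumerate}
\item the top-degree homogeneous part of $f$ is not identically zero on $\Lambda$;
\item for every separable $A$ that is not a left factor of $f$, there are points $\ba,\bb$ of $\Lambda$ such that $A$ is not a left factor of $f(\ba+\tau\bb)\in\KK[\tau]$.
\end{enumerate}
\end{defn}

Fix a separable $A$ of degree $k\ge2$. Call $\ba$ \emph{regular} if $f(\ba)$ is not one of the finitely many values that $A$ takes at the roots of $A'$. For regular $\ba$, the equation $A(z)=f(\ba)$ has $k$ simple roots $\zeta$. Each root lifts to a series $\eta\in\KK[[\bx]]$ with $A(\eta)=f(\ba+\bx)$ and $\eta(\mathbf 0)=\zeta$. We call these $k$ series the \emph{branches} at $\ba$, and write $\eta_j$ for the homogeneous part of degree $j$.

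\begin{lem}\label{lem:branch}
Let $\ba$ be regular and let $\eta$ be a branch at $\ba$.
\begin{enumerate}
\item For $j\le d$, the polynomial $\eta_j$ is a test for $f$.
\item $\eta$ is a polynomial iff $\eta_j=0$ for all $d/k<j\le d$. Likewise, $\eta(\tau\bb)$ is a polynomial in $\tau$ iff $\eta_j(\bb)=0$ for all $d/k<j\le d$.
\item Suppose that for each branch $\eta$ at $\ba$, the curve $\Lambda$ has a point $\bb$ for which $\eta(\tau\bb)$ is not a polynomial. Then $\Lambda$ has a point $\bb$ such that $A$ is not a left factor of $f(\ba+\tau\bb)$.
\end{enumerate}
\end{lem}

\begin{proof}
For Item~1, let $\sum_lc_l(z-f(\ba))^l$ be the inverse series of $A$ with constant term $\eta(\mathbf 0)$, and let $\Gamma$ be its truncation to $l\le d$. Then $\eta$ and $\Gamma(f(\ba+\bx))$ agree up to degree $d$.

For Item~2, a polynomial $\eta$ with $A(\eta)=f(\ba+\bx)$ has degree at most $d/k$. Conversely, suppose the listed parts vanish, and let $\psi=\sum_{j\le d/k}\eta_j$. Then $A(\psi)$ and $f(\ba+\bx)$ agree up to degree $d$, and both have degree at most $d$. So they are equal, and $\eta=\psi$ by uniqueness of the lift. The same argument applies to $\eta(\tau\bb)$.

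For Item~3, each branch has some $j$ with $d/k<j\le d$ for which $\eta_j$ is not identically zero on $\Lambda$. Choose a point $\bb$ of $\Lambda$ at which these $k$ polynomials are all nonzero. Then no $\eta(\tau\bb)$ is a polynomial. But if $f(\ba+\tau\bb)=A(\psi)$, then $\psi=\eta(\tau\bb)$ for the branch with constant term $\psi(0)$.
\end{proof}

\begin{lem}\label{lem:tests}
If $H$ hits every nonzero test for $f$, then every curve $\Lambda$ through $H$ is good for $f$.
\end{lem}

\begin{proof}
The top-degree part of $f$ is a test, which gives the first condition. Let $A$ be separable and not a left factor of $f$, so that $k=\deg A\ge2$. Since $H$ hits every $f-c$, the polynomial $f$ is non-constant on $\Lambda$. Hence $\Lambda$ has a regular point $\ba$.

No branch $\eta$ at $\ba$ is a polynomial, so each has $\eta_j\ne0$ for some $d/k<j\le d$. This $\eta_j$ is a test, so $\eta_j(\bb)\ne0$ for some $\bb\in H$. Items~2 and~3 of Lemma~\ref{lem:branch} finish the proof.
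\end{proof}

\paragraph{Bounded Individual Degree.}
When each variable has small degree, it is cheaper to look along the coordinate directions.

\begin{lem}\label{lem:individual}
Suppose $f$ has at most $s$ monomials and degree at most $\delta$ in each variable. Suppose $H$ contains $\be_1,\dots,\be_n$ and hits all nonzero polynomials of degree at most $2\delta^2d$ with at most $((n\delta+1)s+1)^{2\delta^2}$ monomials. Then every curve $\Lambda$ through $H$ is good for $f$.
\end{lem}

\begin{proof}
The first condition is immediate. Let $A$ be separable of degree $k\ge2$ and not a left factor of $f$. Write $f(\bx+\tau\be_i)=\sum_{m=0}^\delta f_{i,m}(\bx)\tau^m$. Each $f_{i,m}$ has at most $s$ monomials.

If $k>\delta$, choose $i$ and $m\ge1$ with $f_{i,m}\ne0$, and $\ba\in H$ with $f_{i,m}(\ba)\ne0$. The degree of $f(\ba+\tau\be_i)$ lies between $1$ and $\delta$, so $A$ is not a left factor of it.

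Now let $k\le\delta$, and write $A(z+w)=\sum_lA_l(z)w^l$. Define $\theta_i=\sum_{j\ge1}\theta_{i,j}(z,\bx)\tau^j$ by the recursion
\[
\theta_i=\sum_{m\ge1}f_{i,m}\,(A')^{2m-2}\tau^m-\sum_{l\ge2}A_l\,(A')^{l-2}\theta_i^l,
\]
where $A'=A'(z)$. Multiplying by $(A')^2$ gives
\[
A(z+A'\theta_i)-A(z)=f(\bx+(A')^2\tau\be_i)-f(\bx).
\]
So if $A(\zeta)=f(\ba)$ and $A'(\zeta)$ is a unit, the coefficient of $\tau^j$ in the lift of $\zeta$ along $\ba+\tau\be_i$ is
\begin{equation}\label{eq:theta}
\theta_{i,j}(\zeta,\ba)/A'(\zeta)^{2j-1}.
\end{equation}
This holds over $\KK$ and also over $\KK[[\bx]]$. Give $z$ weight $1$, and give $f$ and each $f_{i,m}$ weight $k$. By induction on $j$, the recursion expresses $\theta_{i,j}$ as a polynomial in these symbols of weight at most $(2j-1)(k-1)+1$. This is at most $2\delta k$ when $j\le\delta$.

Let $\ba_0\in\KK^n$ be any regular point and $\eta$ a branch at $\ba_0$. We claim that $\theta_{i,j}(\eta,\ba_0+\bx)\ne0$ for some $i$ and some $\delta/k<j\le\delta$. Otherwise, by \eqref{eq:theta}, the coefficient of $\tau^j$ in $\eta(\bx+\tau\be_i)$ vanishes for all these $i,j$. Apply the truncation argument of Lemma~\ref{lem:branch}(2) in the variable $\tau$, over $\KK[[\bx]]$ and with $\delta$ in place of $d$. It shows that $\eta$ has degree at most $\delta/k$ in each $x_i$. Then $\eta$ is a polynomial, contrary to the choice of $A$.

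As $\KK$ is infinite, some linear combination $\theta$ of the $\theta_{i,j}$ with $\delta/k<j\le\delta$ is nonzero on all $k$ branches at $\ba_0$. Let $\Theta(\bx)\ne0$ be the product of $\theta(z,\bx)$ over the $k$ roots $z$ of $A(z)-f(\bx)$. The elementary symmetric functions of these roots are constants, except for the $k$-th, which is affine in $f$. So $\Theta$ is a polynomial of weight at most $2\delta k^2$ in $f$ and the $f_{i,m}$, and hence of degree at most $2\delta^2$ in them. Therefore $H$ hits $\Theta$.

Since $H$ also hits every $f-c$, the curve has a regular point $\ba$ with $\Theta(\ba)\ne0$. By \eqref{eq:theta}, each branch $\eta$ at $\ba$ has some $i$ for which $\eta(\tau\be_i)$ has a nonzero coefficient in a degree above $\delta/k$. Such a series is not a polynomial, because $A(\eta(\tau\be_i))$ has degree at most $\delta$. Now apply Lemma~\ref{lem:branch}(3).
\end{proof}

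\section{Hitting Sets for Constant-Depth Circuits}\label{sec:depth}

This section is independent of the previous one. Its goal is the following theorem.

\begin{thm}\label{thm:hitting}
For every $\Delta$ there is a constant $c$ such that the following holds whenever $p>d$ and $s\ge n$. Let $M=2^{(\log sd)^c}$. In time $\poly(M,\log q)$ one can construct an extension $\EE$ of $\FF_q$ with $|\EE|\le qM$, and a hitting set $H\subseteq\EE^n$ with $|H|\le M$ for polynomials of degree at most $d$ computed over $\KK$ by circuits of size $s$ and product-depth $\Delta$.
\end{thm}

We first construct a polynomial $\Phi$ that is not a root of any small circuit. Fix a size bound $S\ge2$ and a product-depth $\Delta$, and set
\begin{equation}\label{eq:params}
t=2\Delta+1,\qquad L=\lceil C_\Delta\log(Sd)\rceil,\qquad k=2\bigl(4(t+2)L\bigr)^{2^t},\qquad N=k^3,
\end{equation}
where $C_\Delta$ is a sufficiently large constant depending on $\Delta$. Let $\EE$ be the smallest extension of $\FF_q$ with more than $4^N$ elements.

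\paragraph{The Rank Measure.}
Let $\bx=(x_1,\dots,x_{2N})$. Give the first $N$ variables bidegree $(1,0)$ and the others bidegree $(0,1)$. For $\beta=(i,j)\in\NN^2$, let $h_\beta$ denote the part of $h$ of bidegree $\beta$. Define the degree $|\beta|=i+j$ and the \emph{weight} $w(\beta)=j-\sqrt2\,i$. For $\beta\ne0$ we have $|j^2-2i^2|\ge1$, and therefore
\begin{equation}\label{eq:dioph}
|w(\beta)|>\frac1{2|\beta|}.
\end{equation}

Let $\mathcal B=\KK[\bx]/(x_1^2,\dots,x_{2N}^2)$. Its part of bidegree $(a,b)$ has dimension $\binom Na\binom Nb$. Put
\[
\beta_0=(a,b)=\Bigl(\Bigl\lfloor \frac N{1+e^{-\sqrt2}}\Bigr\rfloor,\Bigl\lfloor \frac N{1+e}\Bigr\rfloor\Bigr),\qquad D_\beta=\dim\mathcal B_{\beta_0+\beta},\qquad D=D_{(0,0)}.
\]
For $0\le r<k$, the ratio $\binom N{a+r+1}/\binom N{a+r}$ is $e^{-\sqrt2}(1+O(k/N))$. The corresponding ratio for $b$ is $e(1+O(k/N))$. Since $N=k^3$ and $k$ is large,
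\begin{equation}\label{eq:dims}
e^{w(\beta)-1}D\le D_\beta\le e^{w(\beta)+1}D\qquad\text{whenever }|\beta|\le k.
\end{equation}

For bihomogeneous $h$, let $\rank(h)$ be the rank of multiplication by $h$ on $\mathcal B_{\beta_0}$. Call $h$ \emph{light} if its degree is at most $k$ and its weight is at most $-L$. By \eqref{eq:dims}, a light polynomial has rank at most $e^{1-L}D$. An element of an ideal annihilates the common kernel of the generators. Hence
\begin{equation}\label{eq:light}
\rank(h)\le Te^{1-L}D\quad\text{if $h$ lies in an ideal generated by $T$ light polynomials.}
\end{equation}

Fix $\gamma=(i,j)$, where $i=\lfloor k/3\rfloor$ and $j$ is the integer nearest to $\sqrt2\,i$. Then $k/2\le|\gamma|\le k$ and $|w(\gamma)|\le1/2$.

\begin{lem}\label{lem:hard}
In time $\poly(2^N,\log q)$ one can find a multilinear $\Phi\in\EE[\bx]$ of bidegree $\gamma$ with $\rank(\Phi)\ge D/6$.
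\end{lem}

\begin{proof}
We use the standard greedy procedure for spaces of matrices. Fix $4^N$ nonzero scalars in $\EE$, and start with $\Phi=0$. As long as possible, increase the rank by adding $c\mathfrak m$ to $\Phi$, where $c$ is one of these scalars and $\mathfrak m$ is a multilinear monomial of bidegree $\gamma$. This stops within $D<4^N$ steps.

Let $r$ be the final rank, and let $Z$ and $Y$ be the kernel and image of $\Phi$. Then $\mathfrak mZ\subseteq Y$ for every $\mathfrak m$. Otherwise, in suitable bases, some minor of order $r+1$ of $\Phi+c\mathfrak m$ would be a polynomial in $c$ with a nonzero linear term and no constant term. It would have at most $r$ nonzero roots, so the procedure could continue.

Fix a monomial order. The space $Z$ has $D-r$ leading monomials. Since $\mathfrak mZ\subseteq Y$, each multilinear monomial of bidegree $\beta_0+\gamma$ divisible by one of them is a leading monomial of $Y$. The divisibility graph between multilinear monomials of bidegrees $\beta_0$ and $\beta_0+\gamma$ is biregular. So $r/D_\gamma\ge(D-r)/D$. As $D_\gamma\ge e^{-3/2}D$, this gives $r\ge D/(1+e^{3/2})\ge D/6$.
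\end{proof}

\paragraph{Passing Through a Gate.}
Let $R$ be the quotient of $\KK[\bx]$ by all monomials of degree greater than $k$, and let $I\subseteq R$ be an ideal. Say that $h\in R$ is \emph{$(J,W)$-null} modulo $I$ if $h_\beta\in I$ whenever $|\beta|\ge J$ and $w(\beta)\le W$. This property is preserved by linear combinations, by increasing $J$ or $I$, and by decreasing $W$.

\begin{lem}\label{lem:compose}
Let $W\ge0$, and let $h\in R$ have zero constant term and be $(J,W+L)$-null modulo $I$. Then one can add at most $(k+1)^3$ light generators to $I$ so that, for every $\varphi\in\KK[z]$, the element $\varphi(h)$ is $(2(W+2L)J^2,W)$-null.
\end{lem}

\begin{proof}
Write $h=h_-+h_+$, where $h_-$ collects the parts of negative weight and $h_+$ those of positive weight. Add to $I$ all $(h_-^l)_\beta$ with $l\le k$, $|\beta|\le k$ and $w(\beta)\le-L$.

Consider a bidegree of weight at most $W$ and degree at least $2(W+2L)J^2$. The corresponding part of $\varphi(h)$ is a linear combination of products $(h_-^l)_\beta\,(h_+^{l'})_{\beta'}$ with $\beta+\beta'$ equal to this bidegree. If $w(\beta)\le-L$, the product lies in the new ideal.

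Otherwise $w(\beta)>-L$ and $w(\beta')<W+L$. Expand the product into terms $h_{\beta_1}\cdots h_{\beta_m}$. In each term, every factor has weight less than $W+L$, and $\sum_r|w(\beta_r)|<W+2L$. If all factors had degree less than $J$, there would be more than $2(W+2L)J$ of them. By \eqref{eq:dioph}, we would then have $\sum_r|w(\beta_r)|>W+2L$, a contradiction. So some factor has degree at least $J$, and this factor lies in $I$.
\end{proof}

\begin{lem}\label{lem:root}
Suppose $p>\max(k,d)$. Let $P(\bx,y)$ be a nonzero polynomial with $\deg_yP\le d$, computed over $\KK$ by a circuit of size $S$ and product-depth $\Delta$. Then $P(\bx,\Phi(\bx))\ne0$.
\end{lem}

\begin{proof}
Suppose otherwise, and write $P=(y-\Phi)^mU$ with $1\le m\le d$ and $U(\bx,\Phi(\bx))\ne0$. Remove all gates that compute the zero polynomial. Choose $\ba\in\KK^{2N}$ such that $U(\ba,\Phi(\ba))\ne0$ and every gate is a nonzero polynomial in $y$ at $\bx=\ba$. Then choose distinct $y_0,\dots,y_{kd}\in\KK$ such that no gate vanishes at any $(\ba,y_r)$.

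Since $p>k$, the series $\log$ and $\exp$, truncated at order $k$, satisfy their usual identities in $R$ and in $R\otimes\KK(y)$. Define
\[
\ell(y)=\Bigl(\log\frac{P(\ba+\bx,y)}{P(\ba,y)}\Bigr)_\gamma.
\]

\emph{Step 1: $\Phi$ is a $\KK$-linear combination of the $\ell(y_r)$.}
The product $P(\ba,y)^k\ell(y)$ is a polynomial in $y$ of degree at most $kd$. By interpolation, $\ell(y)$ is a combination of the $\ell(y_r)$ with coefficients in $\KK(y)$. So its residue at $y=\Phi(\ba)$ is a $\KK$-linear combination of them. Put $\widetilde\Phi=\Phi(\ba+\bx)-\Phi(\ba)$. Then
\[
\log\frac{P(\ba+\bx,y)}{P(\ba,y)}=-m\sum_{l=1}^k\frac{\widetilde\Phi^{\,l}}{l\,(y-\Phi(\ba))^l}+\log\frac{U(\ba+\bx,y)}{U(\ba,y)}.
\]
The last term has no pole at $y=\Phi(\ba)$. So the residue of $\ell$ is $-m\widetilde\Phi_\gamma=-m\Phi$, and $m\ne0$ in $\KK$ because $p>d$.

\emph{Step 2: each $\ell(y_r)$ lies in an ideal generated by at most $(S+1)(k+1)^3$ light polynomials.}
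Let $\mu=2(t+2)L$. For $0\le i\le t$, set
\[
J_i=(2\mu)^{2^i}/\mu,\qquad W_i=1+(t-i)L.
\]
Then $J_0=2$ and $J_{i+1}=\mu J_i^2\ge2(W_{i+1}+2L)J_i^2$. Thus Lemma~\ref{lem:compose} turns $(J_i,W_i)$-null elements into $(J_{i+1},W_{i+1})$-null ones.

Evaluate the circuit at $(\ba+\bx,y_r)$ in $R$. Starting with $I=0$, we enlarge $I$ so that each gate of product-depth $i$ is $(J_{2i},W_{2i})$-null. The inputs have degree at most $1$, so they are $(J_0,W_0)$-null. Sum gates preserve the property.

Consider a product gate of product-depth $i+1$. Its inputs are $c_j(1+h_j)$, where $c_j\ne0$ and $h_j$ is $(J_{2i},W_{2i})$-null with zero constant term. The gate equals a constant times $\exp\bigl(\sum_j\log(1+h_j)\bigr)$. Apply Lemma~\ref{lem:compose} once for each logarithm and once for the exponential. This makes the gate $(J_{2i+2},W_{2i+2})$-null.

One last application, at the output, makes $\log\bigl(P(\ba+\bx,y_r)/P(\ba,y_r)\bigr)$ a $(J_t,1)$-null element. Since $|\gamma|\ge k/2\ge J_t$ and $w(\gamma)\le1$, we get $\ell(y_r)\in I$. The lemma was applied at most $S+1$ times. Finally, all generators are bihomogeneous and $|\gamma|\le k$, so the membership also holds in $\KK[\bx]$.

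Combining the two steps with \eqref{eq:light} gives
\[
\rank(\Phi)\le(kd+1)(S+1)(k+1)^3e^{1-L}D.
\]
As $k$ is polynomial in $L$, the right side is less than $D/6$ when $C_\Delta$ is large enough. This contradicts Lemma~\ref{lem:hard}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hitting}]
Use \eqref{eq:params} with product-depth $\Delta+1$ and with $S$ a sufficiently large constant times $s^3$. Then $k$ and $N$ are polynomial in $\log(sd)$. If $p\le k$, then $d<k$. In this case polynomials of degree at most $d$ have at most $(n+1)^k$ monomials, and Theorem~\ref{thm:known}(1) suffices. So assume $p>k$.

Choose a prime $r$ between $2N$ and $4N$. Take $n$ distinct polynomials over $\FF_r$ of degree less than $\lceil\log n\rceil$. Their graphs on $2N$ fixed points are sets $S_1,\dots,S_n\subseteq\FF_r^2$ of size $2N$, any two of which share at most $\log n$ elements. Let $\mathbf z$ be variables indexed by $\FF_r^2$.

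We claim that $F(\Phi(\mathbf z_{S_1}),\dots,\Phi(\mathbf z_{S_n}))\ne0$ for every nonzero $F$ in the class. If not, make the substitutions one at a time, and let the $j$-th be the first that produces zero. Just before it, rename the $j$-th variable of $F$ as $y$. Fix all variables other than $y$ and $\mathbf z_{S_j}$ to constants in $\KK$, keeping the polynomial nonzero. The result $P(\mathbf z_{S_j},y)$ has $\deg_yP\le d$ and vanishes at $y=\Phi(\mathbf z_{S_j})$.

Each $\Phi(\mathbf z_{S_i})$ with $i<j$ has become a multilinear polynomial in at most $\log n$ variables, so it has at most $n$ monomials. Hence $P$ has a circuit of size $s+O(n^2\log n)\le S$ and product-depth $\Delta+1$. This contradicts Lemma~\ref{lem:root}.

The substituted polynomial has degree at most $dk$. Fix a subset of $\EE$ of size $dk+1$, and let $H$ consist of the points $(\Phi(\mathbf z_{S_1}),\dots,\Phi(\mathbf z_{S_n}))$ for which all coordinates of $\mathbf z$ lie in this subset. Then $H$ is a hitting set, and $\log|H|=O(N^2\log(dk))$.
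\end{proof}

\section{Proofs of the Main Theorems}

We now describe the generator, which is the same in all of our results apart from the choice of $H$.

\begin{construction}\label{con:prg}
Let $H\subseteq\EE^n$ be given.
\begin{itemize}
\item Let $Q$ be the least power of $|\EE|$ with $Q\ge24d^7|H|/\eps$, and let $\Tr:\FF_Q\to\FF_q$ be the trace.
\item Interpolate a curve $\Lambda\in\FF_Q[\alpha]^n$ of degree less than $|H|$ through the points of $H$.
\item For $\bal,\mathbf y\in\FF_Q^3$, output
\[
G(\bal,\mathbf y)=\Tr\bigl(y_1\Lambda(\alpha_1)+y_2\Lambda(\alpha_2)+y_3\Lambda(\alpha_3)\bigr),
\]
where the trace is applied to each coordinate.
\end{itemize}
\end{construction}

The seed length is $6\log Q$. When $q\ge d^4/\eps^2$, this is $O(\log|H|+\log|\EE|)$. Given $H$, the field $\FF_Q$, the curve and the output can all be computed in time $\poly(n,Q)$.

For a polynomial $h$, put
\[
h_{\bal}(\bsi)=h\bigl(\sigma_1\Lambda(\alpha_1)+\sigma_2\Lambda(\alpha_2)+\sigma_3\Lambda(\alpha_3)\bigr).
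\]
The next lemma shows that this restriction preserves indecomposability up to a Frobenius power.

\begin{lem}\label{lem:reduction}
Let $f=g(h)$ be non-constant of degree at most $d$, with $h$ indecomposable over $\KK$. Suppose $\Lambda$ is good for $f$. Then, with probability at least $1-\eps/2$ over $\bal\in\FF_Q^3$, we have $h_{\bal}=v^{p^e}$ for some $e\ge0$ and some indecomposable $v\in\KK[\bsi]$.
\end{lem}

\begin{proof}
First regard $\bal$ as variables. By Definition~\ref{defn:good}(1), $f_{\bal}$ is non-constant in $\bsi$, and so is $h_{\bal}$. Write $h_{\bal}(\bsi)=u_{\bal}(\sigma_1^{p^e},\sigma_2^{p^e},\sigma_3^{p^e})$ with $e$ maximal, and let $m\le d$ be the degree of $u_{\bal}$ in $\bsi$. Let $\Omega\subseteq\KK^3$ be the set of $\bal$ for which $u_{\bal}$ has degree $m$ and is not a polynomial in $\sigma_1^p,\sigma_2^p,\sigma_3^p$. This set is nonempty and Zariski open.

We first find one $\bal\in\Omega$ for which $u_{\bal}$ is indecomposable. Choose $\alpha_1$ so that $\varphi(\sigma)=f(\sigma\Lambda(\alpha_1))$ is non-constant and $\Omega$ meets $\{\alpha_1\}\times\KK^2$. Each requirement excludes only finitely many values.

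Up to substitutions $z\mapsto cz+c'$ with $c\ne0$, the polynomial $\varphi$ has finitely many left factors. Indeed, a decomposition $\varphi=A(\psi)$ is determined up to such a substitution by the field $\KK(\psi)$. The simple finite extension $\KK(\sigma)/\KK(\varphi)$ has only finitely many intermediate fields.

For a separable left factor $A$ of $\varphi$ that is not a left factor of $f$, consider
\[
Z_A=\{(\alpha_2,\alpha_3):A\text{ is a left factor of }f(\Lambda(\alpha_2)+\tau\Lambda(\alpha_3))\}.
\]
The map $\psi\mapsto A(\psi)$, from polynomials of degree at most $d/\deg A$ to polynomials of degree at most $d$, is a finite morphism. This is because each value $\psi(c)$ is integral over the coefficients of $A(\psi)$. So its image is closed, and hence $Z_A$ is closed. By Definition~\ref{defn:good}(2), $Z_A\ne\KK^2$. We can therefore choose $(\alpha_2,\alpha_3)$ outside the finitely many sets $Z_A$, with $\bal\in\Omega$.

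For this $\bal$, every separable left factor of $f_{\bal}$ is a left factor of $f$. To see this, restrict $f_{\bal}$ to $\bsi=(\sigma,0,0)$ and to $\bsi=(0,1,\tau)$.

Suppose now that $u_{\bal}$ has a left factor $B$ of degree at least $2$. Then $B$ is separable, since $\bal\in\Omega$. Let $g_0$ be the separable part of $g$. The separable part of $g\circ B$ has degree $\deg g_0\cdot\deg B$. It is a left factor of $f_{\bal}$, and hence of $f$. This contradicts Lemma~\ref{lem:maximal}. So $u_{\bal}$ is indecomposable.

By Lemma~\ref{lem:facts}(2) and Theorem~\ref{thm:kaltofen}, some Noether form $\Psi$ satisfies $\Psi(u_{\bal}-t)\ne0$ at this point. Regarding $\bal$ as variables again, $\Psi(u_{\bal}-t)$ is a nonzero polynomial in $\bal$ and $t$ whose degree in $\bal$ is at most $12d^6\cdot d|H|$. By the Schwartz--Zippel lemma, it stays nonzero for random $\bal\in\FF_Q^3$, except with probability $12d^7|H|/Q\le\eps/2$.

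When it stays nonzero, $u_{\bal}$ is indecomposable, by the same two results. Let $v$ be obtained from $u_{\bal}$ by taking the $p^e$-th root of each coefficient. Then $v$ is indecomposable and $h_{\bal}=v^{p^e}$.
\end{proof}

\begin{lem}\label{lem:fool}
Let $q\ge Cd^4/\eps^2$, and let $f\in\FF_q[\bx]$ be non-constant of degree at most $d$. If $\Lambda$ is good for $f$, then $G$ fools $f$ with error $\eps$.
\end{lem}

\begin{proof}
Write $f=g(h)$ over $\FF_q$ with $h$ indecomposable. By Lemma~\ref{lem:facts}(1), $h$ is also indecomposable over $\KK$. Fix $\bal$ satisfying the conclusion of Lemma~\ref{lem:reduction}.

Let $\omega_1,\dots,\omega_\rho$ be a basis of $\FF_Q$ over $\FF_q$, with dual basis $\omega_1^*,\dots,\omega_\rho^*$ under the trace. In this basis, $G(\bal,\cdot)$ is an $\FF_q$-linear map whose matrix $M$ has the columns $\Tr(\omega_l\Lambda(\alpha_r))$. Since
\[
\Lambda(\alpha_r)=\sum_l\omega_l^*\,\Tr(\omega_l\Lambda(\alpha_r)),
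\]
the polynomial $h_{\bal}$ is obtained from $h\circ M$ by a $\KK$-linear substitution. In particular, $h\circ M$ is non-constant.

Write $h\circ M=g_1(h_1)$ over $\FF_q$ with $h_1$ indecomposable. Then $g_1$ is a left factor of $h_{\bal}=v^{p^e}$, and so is its separable part. By Lemma~\ref{lem:maximal}, that separable part is linear. So $g_1(z)=cz^{p^i}+c'$ with $c\ne0$, and $g_1$ permutes $\FF_q$.

By Lemma~\ref{lem:facts}(3) applied to $h_1$, the distribution of $h(G(\bal,\mathbf y))$ over uniform $\mathbf y$ is $C_0d^2/\sqrt q$-close to uniform. The same bound holds for $h(\bU_{\FF_q^n})$. Applying $g$ cannot increase statistical distance. Averaging over $\bal$, the error is at most $\eps/2+2C_0d^2/\sqrt q$, which is at most $\eps$ when $C\ge16C_0^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
Use Construction~\ref{con:prg}. Constant polynomials are fooled trivially. For the others, combine Lemmas~\ref{lem:tests} and~\ref{lem:fool}.
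\end{proof}

To apply the theorem we need the complexity of the tests. The polynomial $\Gamma(f(\ba+\tau\bx))$ has degree at most $d^2$ in $\tau$. Interpolating in $\tau$ shows that every test for $f$, including $f-c$, has the form
\begin{equation}\label{eq:testform}
\sum_{r=0}^{d^2}\ \sum_{l=0}^{d}c_{r,l}\,f(\ba+\tau_r\bx)^l,\qquad c_{r,l},\tau_r\in\KK.
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:general}]
In each of the three models, \eqref{eq:testform} has size $(nsd)^{O(1)}$ if $f$ has size $s$. Tests have degree at most $d$, so Theorem~\ref{thm:transfer} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:depth}]
By \eqref{eq:testform}, the tests have circuits of size $(nsd)^{O(1)}$ and product-depth $\Delta+1$, and they have degree at most $d<p$. Take $H$ from Theorem~\ref{thm:hitting} and apply Theorem~\ref{thm:transfer}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
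A sparse polynomial has a circuit of size $O(sd+n)$ and product-depth $1$. So Item~1 follows from Theorem~\ref{thm:depth}.

For Item~2, write $l\le d$ in base $p$ as $l=\sum_il_ip^i$. Then $f^l=\prod_i(f^{p^i})^{l_i}$, and each $f^{p^i}$ has at most $s$ monomials. So $f^l$ has at most $s^{p(1+\log d)}$ monomials. Under $\bx\mapsto\ba+\tau_r\bx$, a monomial becomes a product of univariate polynomials. By \eqref{eq:testform}, every test is therefore a sum of
\[
w\le(d^2+1)(d+1)s^{p(1+\log d)}=2^{O(\lambda)}
\]
products of univariate polynomials of degree at most $d^2$. Theorem~\ref{thm:known}(2) gives a hitting set of size $2^{O(\lambda\log\lambda)}$, and Theorem~\ref{thm:transfer} applies.

For Item~3, we may assume $d\le n\delta$. Theorem~\ref{thm:known}(1) gives a set $H$ of size $(ns\delta)^{O(\delta^2)}$ that satisfies the hypothesis of Lemma~\ref{lem:individual} once the unit vectors are added. The curve in Construction~\ref{con:prg} is then good for every non-constant $f$ in the class, and Lemma~\ref{lem:fool} completes the proof.
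\end{proof}

\section{Open Problems}

The first problem is to remove the condition on the characteristic in Theorem~\ref{thm:depth}. This would also close the remaining range in Theorem~\ref{thm:sparse}. Theorem~\ref{thm:transfer} holds in every characteristic, so only the hitting set is missing. The main obstacle is in Lemma~\ref{lem:root}, where the multiplicity of the root may be divisible by $p$.

A second problem concerns efficiency. Is seed length $O(\log(nsd)+\log q)$ achievable for sparse polynomials of unrestricted individual degree? And can a generator with the seed length of Theorem~\ref{thm:depth} be evaluated in polynomial time? Ours takes quasi-polynomial time, in part because $\Phi$ is found by a greedy search.

Finally, our error is at least of order $d^2/\sqrt q$, as in earlier work based on indecomposability. An error well below $1/q$ would allow one to count the common zeros of several circuits. It seems to require preserving more of the geometry of $f$ than its left factors.

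\begin{thebibliography}{CHLLTV26}

\bibitem[AGKST23]{AGKST23} P.~Amireddy, A.~Garg, N.~Kayal, C.~Saha and B.~Thankey. Low-depth arithmetic circuit lower bounds: bypassing set-multilinearization. ICALP 2023.

\bibitem[BDN09]{BDN09} A.~Bodin, P.~D\`ebes and S.~Najib. Indecomposable polynomials and their spectrum. \emph{Acta Arithmetica} 139, 2009.

\bibitem[BKRRSS25]{BKRRSS25} S.~Bhattacharjee, M.~Kumar, S.~Rai, V.~Ramanathan, R.~Saptharishi and S.~Saraf. Closure under factoring from a result of Furstenberg. Preprint, 2025.

\bibitem[Bog05]{Bog05} A.~Bogdanov. Pseudorandom generators for low degree polynomials. STOC 2005.

\bibitem[CG26]{CG26} G.~Cohen and N.~Goldgraber. Optimal PRGs for low-degree polynomials over polynomial-size fields. arXiv:2602.10030, 2026.

\bibitem[CHLLTV26]{CHLLTV26} E.~Chattopadhyay, P.~Hatami, C.~H.~Lee, S.~Lovett, A.~Tal and E.~Viola. Exponential correlation bounds for polynomials. arXiv:2609.28839, 2026.

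\bibitem[CN10]{CN10} G.~Ch\`eze and S.~Najib. Indecomposability of polynomials via Jacobian matrix. \emph{Journal of Algebra} 324, 2010.

\bibitem[CS26]{CS26} A.~Chuyoon and A.~Shpilka. On factorization of sparse polynomials of bounded individual degree. arXiv:2603.07589, 2026.

\bibitem[DGV24]{DGV24} A.~Dwivedi, Z.~Guo and B.~L.~Volk. Optimal pseudorandom generators for low-degree polynomials over moderately large fields. arXiv:2402.11915, 2024.

\bibitem[DV22]{DV22} H.~Derksen and E.~Viola. Fooling polynomials using invariant theory. FOCS 2022.

\bibitem[GKS17]{GKS17} R.~Gurjar, A.~Korwar and N.~Saxena. Identity testing for constant-width, and any-order, read-once oblivious arithmetic branching programs. \emph{Theory of Computing} 13(2), 2017.

\bibitem[Kal95]{Kal95} E.~Kaltofen. Effective Noether irreducibility forms and applications. \emph{Journal of Computer and System Sciences} 50, 1995.

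\bibitem[KI04]{KI04} V.~Kabanets and R.~Impagliazzo. Derandomizing polynomial identity tests means proving circuit lower bounds. \emph{Computational Complexity} 13, 2004.

\bibitem[KLSS17]{KLSS17} N.~Kayal, N.~Limaye, C.~Saha and S.~Srinivasan. An exponential lower bound for homogeneous depth four arithmetic formulas. \emph{SIAM Journal on Computing} 46, 2017.

\bibitem[KS01]{KS01} A.~Klivans and D.~Spielman. Randomness efficient identity testing of multivariate polynomials. STOC 2001.

\bibitem[KSS15]{KSS15} S.~Kopparty, S.~Saraf and A.~Shpilka. Equivalence of polynomial identity testing and polynomial factorization. \emph{Computational Complexity} 24, 2015.

\bibitem[LST21]{LST21} N.~Limaye, S.~Srinivasan and S.~Tavenas. Superpolynomial lower bounds against low-depth algebraic circuits. FOCS 2021.

\bibitem[NW94]{NW94} N.~Nisan and A.~Wigderson. Hardness vs randomness. \emph{Journal of Computer and System Sciences} 49, 1994.

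\bibitem[SW01]{SW01} A.~Shpilka and A.~Wigderson. Depth-3 arithmetic circuits over fields of characteristic zero. \emph{Computational Complexity} 10, 2001.

\bibitem[Vio09]{Vio09} E.~Viola. The sum of $d$ small-bias generators fools polynomials of degree $d$. \emph{Computational Complexity} 18, 2009.

\end{thebibliography}

\end{document}
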